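\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbf E}\newcommand{\PP}{\mathbf P}
\newcommand{\var}{\operatorname{Var}}\newcommand{\cov}{\operatorname{Cov}}
\newcommand{\vol}{\operatorname{Vol}}\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bcal}{\mathcal B}\newcommand{\ccal}{\mathcal C}
\newcommand{\ecal}{\mathcal E}\newcommand{\fcal}{\mathcal F}
\newcommand{\gcal}{\mathcal G}\newcommand{\lcal}{\mathcal L}
\newcommand{\mcal}{\mathcal M}\newcommand{\tcal}{\mathcal T}
\newcommand{\ucal}{\mathcal U}
\newcommand{\ep}{\varepsilon}\newcommand{\al}{\alpha}\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}\newcommand{\Ga}{\Gamma}\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}\newcommand{\Om}{\Omega}
\newcommand{\br}[1]{\langle #1\rangle}
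\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\numberwithin{equation}{section}

\title[The maximum of the potential of random zeros]
{The Fyodorov--Hiary--Keating law for random zeros on complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the logarithmic potential of the common zeros of two Gaussian holomorphic sections of the $k$-th power of a positive line bundle on a compact complex surface. It is a log-correlated field in four real dimensions. We prove that its maximum, centered at $\sqrt{2\zeta(3)}\,(\log k-\frac38\log\log k)$, converges in law to a randomly shifted Gumbel variable. We also obtain Fisher--Hartwig asymptotics for its joint exponential moments.
\end{abstract}

\maketitle

\section{Introduction}

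Zeros of Gaussian holomorphic sections of high powers $L^k$ of a positive line bundle are equidistributed \cite{SZ1} and have universal local correlations \cite{BSZ}. Their fluctuations have mostly been studied through a fixed test function. In one variable, variance asymptotics and central limit theorems are due to Sodin--Tsirelson \cite{ST} and Nazarov--Sodin \cite{NS}. Shiffman--Zelditch \cite{SZ3,SZ4} found the leading term of the variance in all codimensions, Shiffman \cite{Sh} gave a complete expansion for divisors, and Guo \cite{Gu} proved central limit theorems in higher codimension. Energies of random zeros are treated in \cite{FZ,MY}.

For the simultaneous zeros of $m$ sections in dimension $m$, the variance of a smooth statistic has order $k^{m-2}$ \cite{SZ4}. Surfaces are therefore critical: every scale between $k^{-1/2}$ and $1$ fluctuates by the same amount. The logarithmic potential of the zeros adds up all these scales, and its extremes lie beyond the reach of variance estimates and central limit theorems. We shall show that they obey the law which Fyodorov, Hiary and Keating \cite{FHK} predicted for characteristic polynomials of random matrices and for the Riemann zeta function.

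Let $(L,h)$ be a positive Hermitian line bundle on a compact connected complex surface $M$. Let $d$, $\Delta$ and $\Om_M$ be the distance, Laplacian and volume form of $\om=\frac i2\Theta_h$. Let $s_1,s_2$ be independent standard Gaussian elements of $H^0(M,L^k)$ for the $L^2$ inner product, and let $Z$ be the sum of the point masses at their common zeros. Fix a real function $G(x,y)=G_x(y)$, smooth off the diagonal, such that $G-\log d$ is smooth near the diagonal. The centered potential of the zeros is
$$U_k(x)=(Z-\E Z,\,G_x).$$
Our main result is the following.

\begin{theo}\label{main}
There are a universal constant $C_*\in(0,\infty)$ and an almost surely positive and finite random variable $D$ such that, for all $y\in\R$,
\begin{multline*}
\lim_{k\to\infty}\PP\Big(\max_MU_k\le\sqrt{2\zeta(3)}\,\big(\log k-\tfrac38\log\log k\big)+y\Big)\\
=\E\exp\Big(-C_*D\,e^{-y\sqrt{8/\zeta(3)}}\Big).
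\end{multline*}
\end{theo}

The variable $D$ is defined in \eqref{D} by a derivative martingale formula. It is the critical chaos mass of the Gaussian field with covariance
$$\ccal(x,y)=\frac1{8\pi^2}\int_M\Delta G_x\,\Delta G_y\,\Om_M=-\log d(x,y)+O(1).$$
We also determine the exponential moments. Put
$$\ccal_0(x)=\lim_{\ep\to0}\Big(\log\ep+\frac1{8\pi^2}\int_{d(x,\cdot)>\ep}(\Delta G_x)^2\,\Om_M\Big).$$

\begin{theo}\label{FH}
There is a universal function $C:(0,\infty)\to(0,\infty)$ such that, for distinct $x_1,\dots,x_p\in M$ and all $\la_1,\dots,\la_p>0$,
$$\E\,e^{\sum\la_iU_k(x_i)}\sim\prod_iC(\la_i)\big(\sqrt k\,e^{\ccal_0(x_i)}\big)^{\zeta(3)\la_i^2/2}\prod_{i<j}e^{\zeta(3)\la_i\la_j\ccal(x_i,x_j)}.$$
\end{theo}

On $\C\mathbb P^2$ we may take $G=\log\sin d$, the projective logarithmic kernel \cite{AAZ}, whose mean is $-\frac14$. This gives:

\begin{cor}
Let $z_1,\dots,z_{k^2}\in\C\mathbb P^2$ be the common zeros of two independent $SU(3)$ polynomials of degree $k$. Then
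$$e^{k^2/4}\Big(\frac{(\log k)^{3/8}}k\Big)^{\sqrt{2\zeta(3)}}\max_x\prod_j\sin d(x,z_j)$$
converges in law to a positive finite random variable.
\end{cor}

For Gaussian log-correlated fields, limit laws of this kind were proved in \cite{Br,BDZ,DRZ}. The nearest Gaussian relative of Theorem \ref{main} is Schweiger's theorem \cite{Sc} on the four-dimensional membrane model. For circular random matrix ensembles the leading order, tightness and convergence in law were obtained in \cite{ABB}, \cite{CMN} and \cite{PZ}, respectively. For planar spectra, see \cite{La} for the leading order and \cite{BDHK,CL} for exponential moments and chaos. We know of no earlier result on the maximum of $U_k$, even to leading order.

We have no usable joint density for the zeros, so the proof rests on two other ingredients. The first is a superexponential tail bound at each scale (\S\ref{s-exp}). The second is a coupling with a white noise, constructed annulus by annulus around finitely many points, whose errors remain harmless on events of probability $k^{-2}$ (\S\ref{s-coup}). The use of approximate independence for random zeros goes back to \cite{NS,Ts}. The barrier method is Bramson's \cite{Br}, concentric decompositions come from Biskup--Louidor \cite{BL}, and clusters are counted as in Pickands \cite{Pi}.

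\section{Background}

Put $n=\frac12\log k$ and $dd^c=\frac i{2\pi}\partial\bar\partial$. Unless otherwise stated, distances $|x-y|=\sqrt k\,d(x,y)$, balls $B(y,R)$, the volume $dV$ and norms of forms refer to the rescaled metric $k\om$. Constants $c,C>0$ do not depend on $k$, which is large, or on base points. The number of zeros is not random, so we may assume that $G-\log d$ vanishes on the diagonal.

We write $Y=O_*(\de)$ if $\|Y\|_p\le Cp^C\de$ for all $p\ge1$. Then $\PP(|Y|>t\de)\le C\exp(-t^c)$.

The Bergman kernel for $dV$ satisfies
\begin{equation}\label{berg}
|\Pi_k(x,y)|\le Ce^{-c|x-y|},\qquad \pi^2\Pi_k(z,w)=e^{z\cdot\bar w}\big(1+O(k^{-1/4})\big).
\end{equation}
The second formula holds for $|z|,|w|\le\sqrt{\log k}$, in rescaled normal coordinates and an adapted holomorphic frame; see \cite{MM,SZ2}. Also $\Theta:=\E Z_{s_i}=k\om/\pi+O(1/k)$. Up to a constant factor we may realize $s_1,s_2$ as Bergman projections of independent $L^k$-valued white noises. Let $\fcal_A$ be the $\sigma$-algebra generated by these noises on $A\subset M$.

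Put $u_i=\log|s_i|^2-\E\log|s_i|^2$. For a real $(1,1)$-form $a$, let
$$\lcal(a)=\zeta(3)^{-1/2}\Big(\int_Mu_1\,\Theta\wedge a+\int_{Z_{s_1}}u_2\,a\Big).$$
Two applications of the Poincar\'e--Lelong formula give $(Z-\E Z,\psi)=\zeta(3)^{1/2}\lcal(dd^c\psi)$.

If $a=\frac i{2\pi}\sum a_j\,dz_j\wedge d\bar z_j$ in a unitary coframe, put
$$\bcal(a,a)=\frac2{\pi^2}\Big[(a_1+a_2)^2-\Big(1-\frac{\zeta(4)}{\zeta(3)}\Big)a_1a_2\Big].$$
This form is positive definite. Let $\xi$ be the Gaussian white noise on real $(1,1)$-forms with $\var\xi(a)=\int\bcal(a,a)\,dV$. This integral is unchanged by rescaling the metric. Since $\int(dd^c\psi)^2=0$,
\begin{equation}\label{bilap}
\var\xi(dd^c\psi)=\frac1{8\pi^2}\int_M(\Delta\psi)^2\,\Om_M.
\end{equation}

Fix a smooth convex function $\phi$ with $\phi(v)=\max(v,0)$ for $|v|\ge1$. For $t\ge0$ let $G_{x,t}=\phi(G_x+t)-t$, which decreases to $G_{x,\infty}=G_x$. Put $a_{x,t}=dd^cG_{x,t}$ and
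\begin{gather*}
X=X_\infty=\zeta(3)^{-1/2}U_k,\qquad X_t(x)=\lcal(a_{x,t}),\\
\Ga_t(x)=\xi(a_{x,t}),\qquad \be_t(x)=\xi\big(1_{d(x,\cdot)>e^{-t}}\,dd^cG_x\big).
\end{gather*}
The eigenvalues of $dd^c\log|z|$ are $0$ and $1/(2|z|^2)$. Hence $\be_t(x)$ is a time-changed Brownian motion, with
$$\var(\be_t-\be_s)=t-s+O(e^{-s}),\qquad t\ge s.$$

Let $\ga=\sqrt8$ and $\theta=\frac1{20}$. Fix an integer $t_0$ such that $a_{x,t}=0$ where $d(x,\cdot)\le e^{-t-t_0}$. For positive integers $K,l$ put
$$D_l^K(x)=(\ga l-\be_l(x))_+\,e^{\ga\be_l(x)-4l}\,1\{\Ga_t(x)\le\ga t+K-t^\theta,\ t=0,\dots,l-t_0\}$$
and $D_l^K(A)=\int_AD^K_l(x)\,\Om_M$. This is a truncated derivative martingale, as in \cite{DRSV}. We shall see that for large $K$ and Jordan measurable $A$, the variables $D_l^K(A)$ converge weakly in $L^2(\PP)$, as $l\to\infty$, to a limit $D^K(A)$. We define
\begin{equation}\label{D}
D=\sup_KD^K(M).
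\end{equation}

We quote two probabilistic inequalities.

\begin{theo}\label{CDP}{\rm\cite[Theorem 1]{CDP}}
Let $g_1,\dots,g_N$ be centered jointly Gaussian vectors whose covariance matrix $(T_{ij})$ is at most $\operatorname{diag}(p_iT_{ii})$. Then $\E\prod f_i(g_i)\le\prod(\E f_i(g_i)^{p_i})^{1/p_i}$ for measurable $f_i\ge0$.
\end{theo}

Write $\br t_T=\min(t,T-t)$ and $\br t=\br t_n$.

\begin{theo}\label{ballot}{\rm\cite[\S\S2.1--2.2]{CHL}}
Fix $A>0$. Let $W$ be a Brownian bridge from $-a$ to $-b$ in time $T$, where $a,b\ge1$. The probability that $W_t\le A\br t_T^\theta$ at all points of a grid with gaps in $[1,3]$ is at most $Cab/T$. If $ab\le T$, the probability that $W_t\le-A\br t_T^\theta$ for all $t$ is at least $cab/T$.
\end{theo}

\section{Local estimates}

\begin{lem}\label{local}
Let $a$ be supported in $B(y,1)$, with $\|a\|_{C^2}\le C$, and let $R\ge1$.

{\rm(i)} $\lcal(a)=O_*(1)$. The difference $\lcal(a)-\E[\lcal(a)|\fcal_{B(y,R)}]$ is $O_*(R^{-50})$ and has $L^2$ norm at most $Ce^{-cR}$.

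{\rm(ii)} Let $e,e'$ have bounded constant coefficients in the rescaling of a fixed smooth unitary coframe. Let $\chi,\chi'$ be cutoffs bounded in $C^2$, with $\chi$ supported in $B(y,1)$ and $\chi'=1$ on $B(y,R)$. Then
$$\cov(\lcal(\chi e),\lcal(\chi'e'))=\bcal(e,e')\int\chi\,dV+O\big(e^{-c\min(R,n^{1/4})}\big).$$
\end{lem}

\begin{proof}
We have $u_i(z)=O_*(1)$, and the area of $Z_{s_1}\cap B(y,1)$ is at most $C+C\int_{B(y,2)}|u_1|$. Minkowski's inequality, conditionally on $s_1$, gives $\lcal(a)=O_*(1)$.

Suppose that $s_i'$ is jointly Gaussian with $s_i$, that the two pairs are independent, and that $\|s_i(z)-s'_i(z)\|_2\le\de$ on $B(y,2)$. Then $\|u_i(z)-u_i'(z)\|_2\le C\de^{1/2}$. So replacing $s_2$ by $s_2'$ changes $\lcal(a)$ by $O(\de^{1/2})$ in $L^1$. To replace $s_1$, first change $\log|s_2|^2$ to $\log(|s_2|^2+\eta)$, at a cost $O(\eta^{1/2})$. For the resulting smooth function $u_2^\eta$,
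$$(Z_{s_1}-Z_{s_1'},u_2^\eta a)=\int(u_1-u_1')\,dd^c(u_2^\eta a),$$
which is $O(\eta^{-C}\de^{1/2})$ in $L^1$. For suitable $\eta$ the total change is $O(\de^c)$.

Resampling the noise outside $B(y,R)$ gives $\de\le Ce^{-cR}$, by \eqref{berg}. Interpolation between $L^1$ and $L^{2p}$ then gives the $L^p$ bound $Cp^Ce^{-cR/p}$. This proves (i).

By (i), in proving (ii) we may cut off $\chi'$ at radius $R'=\min(R,n^{1/4})$. Let $f$ be the Gaussian entire function with covariance $\pi^{-2}e^{z\cdot\bar w}$. By \eqref{berg} and Cauchy's estimates, the covariance operators of $s_i$ and $f$ in the Bergman space of the ball of radius $4R'$ differ by $O(k^{-1/5})$ in trace norm. The Powers--St\o rmer inequality $\|A^{1/2}-B^{1/2}\|_{HS}^2\le\|A-B\|_{\rm tr}$ couples them to within $k^{-c}$. By the stability estimate just proved, it suffices to compute in the flat model.

There $\cov(u_i(z),u_i(0))=g(z):=\sum_{j\ge1}j^{-2}e^{-j|z|^2}$; see \cite[Theorem 3.1]{SZ3}. For constant diagonal $a$, put $P_a=a_2\partial_1\bar\partial_1+a_1\partial_2\bar\partial_2$. The density of $\zeta(3)^{1/2}\lcal(a)$ is $\pi^{-2}[(a_1+a_2)(u_1+u_2)+u_2P_au_1]$. Its covariance kernel is
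$$\pi^{-4}\big[2(a_1+a_2)^2g+g\,P_a^2g\big]$$
(compare \cite[\S3]{SZ4}). This is integrable, since $\nabla^4g=O(|z|^{-2})$ at $0$. We have $\int g=\pi^2\zeta(4)$. Since $g$ is radial, Plancherel's theorem gives
$$\int(P_ag)^2=\tfrac13(a_1^2+a_1a_2+a_2^2)\int(P_Ig)^2,$$
where $I$ has $a_1=a_2=1$. Finally,
\begin{align*}
\int(P_Ig)^2&=\pi^2\sum_{i,j}\frac1{ij}\int_0^\infty t(it-2)(jt-2)e^{-(i+j)t}dt\\
&=\sum_{i,j}\frac{6\pi^2}{(i+j)^4}=6\pi^2(\zeta(3)-\zeta(4)).
\end{align*}
So the kernel has integral $\zeta(3)\bcal(a,a)$, and (ii) follows by polarization.
\end{proof}

Fix a maximal $\frac12$-separated net and a partition of unity $\chi_y$ indexed by it, with $\chi_y$ supported in $B(y,1)$ and bounded in $C^2$.

\begin{lem}\label{sums}
For each net point $y$, let $a_y$ be supported in $B(y,1)$ with $\|a_y\|_{C^2}\le w_y$, and let $A_y\subset M$ be a Borel set. Then $\sum\lcal(a_y)=O_*\big((\sum w_y^2)^{1/2}\big)$ and
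$$\sum_y\big(\lcal(a_y)-\E[\lcal(a_y)|\fcal_{A_y}]\big)=O_*\Big(\Big[\sum_y\frac{w_y^2}{(1+\dist(y,A_y^c))^{10}}\Big]^{1/2}\Big).$$
\end{lem}

\begin{proof}
By Lemma \ref{local}(i), $\lcal(a_y)$ is a telescoping sum over dyadic $R$ of centered $\fcal_{B(y,R)}$-measurable terms of size $O_*(w_yR^{-50})$. For each $R$ these terms fall into $O(R^4)$ families of independent variables. Apply the Marcinkiewicz--Zygmund inequality to each family and sum. For the second assertion, note that $1-\E[\,\cdot\,|\fcal_{A_y}]$ preserves these properties and kills the terms with $B(y,R)\subset A_y$.
\end{proof}

A {\it cell\/} is a compact set of diameter at most $C$ that contains a ball of radius $c$.

\begin{lem}\label{sup}
Let $0\le\tau\le n$. The oscillation of $X_\tau$ on a ball of bounded radius is $O_*(e^{\tau-n})$.

Let $q$ be a cell or a point, let $t\in[\tau,n]\cup\{\infty\}$, and put $V=\sup_q(X_t-X_\tau)$. Suppose that $R\ge ce^{n-\tau}$ and that $A$ contains the $R$-neighborhoods of the supports of $G_{y,t}-G_{y,\tau}$ for $y\in q$. Then $V-\E[V|\fcal_A]=O_*(1/R)$.
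\end{lem}

\begin{proof}
Primes will denote resampling outside $A$; it suffices to bound $V-V'$. Apply Lemma \ref{sums} to the $y$-derivatives of the test forms, and use Sobolev's inequality. This gives the first assertion, and the second for $t\le n$.

For $t=\infty$, put $f=X_n-X_\tau$, $S=X-X_n$ and $S_v=X_{n+v}-X_n$. Then $S\le C$ and $S\le S_v+Ce^{-4v}$, because $G_{y,t}$ decreases in $t$. Also $\sup_qS=O_*(1)$. For a cell, this follows by averaging $S$ against a smooth bump and using Lemma \ref{local}. For a point, it follows because the number of nearby zeros and $\log_+(1/\text{distance to the nearest zero})$ are both $O_*(1)$.

If no zero $z$ has $G_y(z)<1-n-v$, then $S(y)\ge S_v(y)$. Otherwise $S_v(y)\le C-cv$. Hence
$$|\sup_q(S+f)-\sup_q(S_v+f)|\le Ce^{-4v}$$
as soon as $v\ge C(1+|\sup_qS|+\operatorname{osc}_qf)$. This fails with probability at most $C\exp(-v^c)$. By Lemma \ref{local}(i), $\E\sup_q|S_v-S_v'|\le Ce^{Cv-cR}$. Take $v$ to be a small multiple of $R$. Then $|V-V'|\le Ce^{-cR}+\sup_q|f-f'|$ outside an event of probability $C\exp(-R^c)$. Since $V-V'=O_*(1)$, the lemma follows.
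\end{proof}

\section{Exponential moments}\label{s-exp}

We first need an overcrowding estimate at the microscopic scale; compare \cite{Kr,SZZ}.

\begin{lem}\label{crowd}
For $1\le\La\le k$, the area of $Z_{s_1}\cap B(y,1)$ exceeds $\La$ with probability at most $C\exp(-c\La^{14/5})$.
\end{lem}

\begin{proof}
Let $f$ represent $s_1$ in an adapted frame. By Jensen's formula, the area is at most $C\log(\sup_{B(y,5)}|f|/\sup_{B(y,1)}|f|)$. The numerator has a Gaussian tail. So it suffices to estimate the probability that $\sup_{B(y,1)}|f|\le e^{-c\La}$.

Put $N=\lfloor\La^{9/10}\rfloor$ and $k'=\lfloor k/2N\rfloor$. The kernel $\Pi_{k'}$ and its first derivatives at $y$ provide sections $\sigma_0,\sigma_1,\sigma_2$ of $L^{k'}$ with bounded sup norms, $\sigma_0(y)=1$, and $\sigma_j=(k'/k)^{1/2}z_j+O(|z|^2)$ for $j=1,2$. Take also a section $\sigma$ of $L^{k-Nk'}$ with $\sigma(y)=1$ and bounded $L^2(dV)$ norm.

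The $N'=\binom{N+2}2$ sections $\sigma\sigma_0^{N-i-j}\sigma_1^i\sigma_2^j$ have $L^2$ norms at most $C^N$. Their $N$-jets form a triangular matrix with diagonal entries at least $(CN)^{-N}$. Hence the covariance determinant of the Taylor coefficients of $f$ of order at most $N$ is at least $(CN)^{-CNN'}$. On the event in question, all these coefficients are at most $C^Ne^{-c\La}$. Its probability is therefore at most $\exp(-c\La N'+CNN'\log CN)$.
\end{proof}

\begin{prop}\label{expmom}
With $V$ as in Lemma \ref{sup}, and for $\la>0$,
$$\E e^{\la V}\le\exp\big(C_\la(1+n-\tau)^{11}\big).$$
The same bound, with $\tau=0$, holds for $\sup_qX_t$.
\end{prop}

\begin{proof}
Let $\nu$ be a signed measure with $|\nu|(B(y,1))\le b$ for all $y$. We claim that
\begin{equation}\label{BL}
\E\exp\Big(\mu\int u_i\,d\nu\Big)\le\exp\big(C\mu^2b\,|\nu|(M)\big)\qquad\text{for }|\mu|b\le c.
\end{equation}
If $\nu=\sum\pm w_j\de_{z_j}$, then \eqref{berg} and Schur's test verify the hypothesis of Theorem \ref{CDP} for $g_j=s_i(z_j)$ and $p_j=Cb/w_j$. Since $\E e^{vu_i(z)}\le e^{Cv^2}$ for $|v|\le\frac12$, we get \eqref{BL}. The general case follows by discretization and Fatou's lemma.

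Now let $V_1=\sup_q(X_{s'}-X_s)$, where $s\le s'\le\min(s+1,n)$, and put $R=e^{n-s}$. The test functions take values in $[-1,0]$ and are supported in a ball of radius $CR$. Thus
$$V_1\le CR^4\quad\text{always}.$$
Their $dd^c$, with its $y$-derivatives, is $O(R^{-2})$.

Let $1\le v\le CR^4$ and $\La=v^{2/5}$. By Lemma \ref{crowd}, outside an event of probability $CR^4\exp(-cv^{28/25})$, the curve $Z_{s_1}$ has area at most $C\La$ in each unit ball meeting the support. Apply \eqref{BL} to the two terms of $\lcal$, to the second conditionally on $s_1$, with $b=C\La R^{-2}$ and $|\nu|(M)\le C\La R^2$. Sobolev's and Jensen's inequalities take care of the supremum over $q$. We get the tail bound $C\exp(-c\min(v^2/\La^2,vR^2/\La))$. Since $R^2\ge cv^{1/2}$,
$$\PP(V_1>v)\le CR^4\exp(-cv^{11/10}),$$
and so $\E e^{\la V_1}\le CR^4\exp(C\la^{11})$. The same holds for $\sup_qX_0$, with $R=e^n$. Finally $X-X_n\le C$, and H\"older's inequality over the scales completes the proof.
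\end{proof}

\section{The Gaussian coupling}\label{s-coup}

Put $\de_i=\exp(-ci^{1/4})$, with $c$ small. Let $P\subset M$ be a set of bounded cardinality. Put $N_i=\bigcup_{x\in P}B(x,e^i)$, $A_0=N_0$ and $A_i=N_i\setminus N_{i-1}$.

\begin{prop}\label{couple}
The noise $\xi$ can be coupled with the sections so that the following hold. Let $\gcal_i$ be generated by $\fcal_{N_i}$ and $\xi|_{N_i}$. Then $\xi|_{M\setminus N_i}$ is independent of $\gcal_i$. If $|\nabla^ja|\le Ce^{-(2+j)i}$ near $A_i$ for $j\le2$, then
\begin{equation}\label{annulus}
\sum_{y\in A_i}\lcal(\chi_ya)-\xi(1_{A_i}a)=O_*(\de_i).
\end{equation}
\end{prop}

\begin{proof}
Cut $M$ into finitely many coordinate patches with piecewise smooth boundaries. On each, choose a $\bcal$-orthonormal frame $e$ of forms as in Lemma \ref{local}(ii). Consider the grid cubes $Q$ of side $b=e^{i/2}$ contained in $A_i$ and in one patch. They cover all of $A_i$ except for volume $O(e^{7i/2})$ and that many net points. Put
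$$V_Q=\vol(Q)^{-1/2}\,\E\Big[\sum_{y\in Q}\lcal(\chi_ye)\Big|\fcal_Q\Big]\in\R^4.$$
By Lemmas \ref{local} and \ref{sums}, $V_Q=O_*(1)$, and its covariance is the identity up to $O(\de_i)$.

Subdivide $Q$ into cubes of side about $b^{1/2}$. By Lemma \ref{sums}, $V_Q$ is within $O(b^{-1/4})$ in $L^2$ of a sum of $O(b^2)$ independent centered vectors, each $O_*(1/b)$. Lindeberg's replacement argument bounds the $1$-Wasserstein distance from this sum to the Gaussian with the same covariance by $Cb^{-c}$. Bounded fourth moments give such a bound for the $2$-Wasserstein distance too.

So we can couple $V_Q$ with a standard Gaussian vector $g_Q$ in such a way that $\|V_Q-g_Q\|_2\le C\de_i$, using auxiliary randomness that is independent for different $Q$. Complete $\xi(1_Qe):=\vol(Q)^{1/2}g_Q$ to a white noise on $Q$, and take $\xi$ independent elsewhere. The independence assertion is then clear.

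In \eqref{annulus}, discard the uncovered region, freeze the coefficients of $a$ on each $Q$, and condition the terms with $y\in Q$ on $\fcal_Q$. By Lemma \ref{sums} this costs $O_*(e^{-i/4})$. What remains is a sum $\sum w_Q\cdot(V_Q-g_Q)$ of $O(e^{2i})$ independent centered terms with $|w_Q|\le Ce^{-i}$. By Rosenthal's inequality, its $L^p$ norm is at most $Cp^C(\de_i+e^{-i/2})$ for $p\ge4$.
\end{proof}

Summing over the annuli, and decreasing $c$, we obtain
\begin{equation}\label{approx}
X_t(y)-\Ga_t(y)=O_*(\de_{n-t})\qquad\text{for }t\le n,\ d(y,P)\le Ce^{-t}.
\end{equation}
Indeed, an annulus with $i<n-t$ carries an extra factor $e^{-2(n-t-i)}$. Likewise $\lcal(a)-\xi(a)=O_*(\de_n)$ for a fixed smooth form $a$.

By an {\it error at time\/} $t\wedge n$ we mean a variable
$$Y=\sup_qX_t-\Ga_{t\wedge n}(y),\qquad t\in[0,n]\cup\{\infty\},$$
where $d(y,P)\le Ce^{-t\wedge n}$ and $q$ is a point or a cell at bounded distance from $y$. Fix a large integer $c_0$ and put $\tau_i=(n-i+c_0)_+$. Set $Y^{(i)}=0$ if $\tau_i\ge t\wedge n$. Otherwise set
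$$Y^{(i)}=\E\Big[\sup_q(X_t-X_{\tau_i})\Big|\fcal_{N_i}\Big]-\big(\Ga_{t\wedge n}(y)-\Ga_{\tau_i}(y)\big).$$
For $i\ge n+2c_0$ we have $N_i=M$, and we set $Y^{(i)}=Y$ instead. The test functions in the last display are supported in $N_{i-1}$. So $Y^{(i)}$ is $\gcal_i$-measurable, and Lemma \ref{sup} and \eqref{approx} give
$$Y-Y^{(i)}=O_*(\de_i).$$
Call $\gcal_i$-measurable variables $\Om_i$ {\it moderate\/} if $\E e^{\la\Om_i}\le\exp(C_\la(1+i)^C)$ for all $\la>0$. By Proposition \ref{expmom}, the $Y^{(i)}$ are moderate.

Consider a list of errors, with boundedly many in each unit time interval. For $i\ge1$ let $\ecal_i\in\gcal_i$ be the event that $|Y^{(i)}-Y^{(i-1)}|>\de_i^{1/2}$ for some listed $Y$, and let $\ecal_0$ be the whole space. Let $J$ be the last $i$ for which $\ecal_i$ occurs. Then
\begin{equation}\label{J}
|Y-Y^{(j)}|\le\ep_j:=\sum_{i>j}\de_i^{1/2}\qquad\text{on }\{J\le j\},
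\end{equation}
and $\ep_j\to0$. Only $O(i)$ of the $Y^{(i)}$ are nonzero, so $\PP(\ecal_i)\le Ci\exp(-\de_i^{-c})$. By Cauchy--Schwarz, for moderate $\Om_j$,
\begin{equation}\label{tail}
\sum_{j\ge r}\E\big[1_{\ecal_j}e^{\Om_j}\big]=O(\exp(-r^A))\qquad\text{for every }A.
\end{equation}

We shall also need to know that the microscopic contribution is universal. Fix $r$. Let $y=x\in P$ be at macroscopic distance from the rest of $P$, and let $t\ge\tau_r$. Put
\begin{equation}\label{H}
\begin{aligned}
H&=Y^{(r)}+\xi\big(1_{B(x,e^r)}a_{x,t\wedge n}\big),\\
\hat H&=\sup_q(X_t-X_{\tau_r})+\lcal(\chi a_{x,\tau_r}),
\end{aligned}
\end{equation}
where $\chi$ is the indicator of $B(x,e^r)$, radially smoothed at unit scale. Then $H$ is moderate, and $H-\hat H=O_*(\de_r)$ by Lemma \ref{sup} and \eqref{annulus}.

The variable $\hat H$ depends only on the sections in a ball of fixed radius. These converge in law to the flat model, whose common zeros are almost surely simple. So for points or cubes $q$ in fixed positions in normal coordinates, the variables $\hat H$ converge jointly in law, as $k\to\infty$, to limits that do not depend on $x$, $M$ or $G$.

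\begin{proof}[Proof of Theorem \ref{FH}]
We work with $X$ in place of $U_k$. Take $P=\{x_1,\dots,x_p\}$ and $Y_i=X(x_i)-\Ga_n(x_i)$. Put $\Phi=\sum\la_i\Ga_n(x_i)$, and let $\Phi_j$ be its part coming from $\xi|_{N_j}$. Since $\Phi-\Phi_j$ is independent of $\gcal_j$, \eqref{J} and \eqref{tail} show that $\{J>r\}$ contributes $O(\exp(-r^A))\,\E e^\Phi$ to both $\E e^{\sum\la_iX(x_i)}$ and $\E e^{\Phi+\sum\la_iY_i^{(r)}}$. Hence
$$\rho_k:=\frac{\E e^{\sum\la_iX(x_i)}}{\E e^\Phi}=e^{O(\ep_r)}\,\frac{\E e^{\Phi_r+\sum\la_iY_i^{(r)}}}{\E e^{\Phi_r}}+O(\exp(-r^A)).$$

The exponent in the last numerator is $\sum\la_iH_i$ plus a Gaussian variable whose variance tends to $0$ as $k\to\infty$. By moderateness we may truncate each $H_i$ above at $r^A$, with $A$ large. We may then discard the event that $|H_i-\hat H_i|>\de_r^{1/2}$ for some $i$. The $\hat H_i$ are asymptotically independent, by \eqref{berg}. So, up to a factor $1+o_r(1)$ and an additive error $O(\exp(-r^A/2))$, every limit point of $\rho_k$ equals $\prod c_r(\la_i)$, where the $c_r(\la)\ge\exp(-C_\la r^C)$ are universal and the exponent $C$ does not depend on $A$. Thus
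$$\lim_{r\to\infty}\limsup_{k\to\infty}\Big|\log\rho_k-\sum\log c_r(\la_i)\Big|=0.$$
The case $p=1$ shows that $\log c_r(\la)$ has a finite limit. By \eqref{bilap}, $\var\Ga_n(x)-n-\ccal_0(x)$ tends to a universal constant, and $\cov(\Ga_n(x_i),\Ga_n(x_j))\to\ccal(x_i,x_j)$ for $i\ne j$. The theorem follows.
\end{proof}

\section{Barrier estimates}

Fix $u\in\R$ and put
$$m_n=\ga n-\frac3{2\ga}\log n,\qquad\al=\frac{m_n+u}n.$$
For $0\le T\le n$,
\begin{equation}\label{slope}
e^{-\al^2T/2}=(1+o(1))\,e^{-4T}\big(n^{3/2}e^{-\ga u}\big)^{T/n}\le C(1+T)^{3/2}e^{-4T}.
\end{equation}
Barriers are imposed on the grid
$$\tcal=\{j\in\N:j\le n/2\}\cup\{n-j:j\in\N,\ j\le n/2-1\},$$
where $0\in\N$.

Let $W$ be a standard Brownian motion. A {\it perturbation\/} is a centered variable $\Lambda$, jointly Gaussian with $W$, such that $\var\Lambda\le C$ and $|\cov(\Lambda,W_s)|\le C$ for all $s$. A {\it perturbed walk of length\/} $T\le n$ consists of variables $\Xi_t=W_t-\al t+\Lambda_t$ for $t\in\tcal\cap[0,T)$, together with $\Xi_T=W_T-\al T+\Lambda_T$.

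\begin{lem}\label{walk}
Fix $A>0$. For $v\ge1$, let $E(v,z)$ be the event that $\Xi_t\le v+A\br t_T^\theta$ for all $t<T$ and $\Xi_T\ge z$.

{\rm(a)} $\PP(E(v,z))\le C(v+|z|)^2e^{-\al z-4T}$.

{\rm(b)} If $\Xi'$ is another perturbation of the same walk, then
$$\PP\big(E(v,-v),\ \Xi'_s\ge-v-A\br s_T^\theta\big)\le e^{Cv-4T}(1+\br s_T)^{-5/4}.$$

{\rm(c)} Suppose that two Brownian motions agree up to time $s$ and have independent increments afterwards, and that the perturbations have bounded covariances with both. The probability that both walks satisfy $\Xi_t\le v-\br t_T^\theta$ for $t<T$ and $\Xi_T\ge-v$ is at most $\exp(Cv+4s-8T-\br s_T^\theta)$.

{\rm(d)} Attach boundedly many perturbations $\Lambda$ to each time $t$. If we also require that $|\Lambda|>w+\br t_T^\theta$ for one of them, the bound in {\rm(a)} gains a factor $Ce^{-cw^2}$.
\end{lem}

\begin{proof}
First suppose that the perturbations vanish. Removing the drift by Girsanov's formula produces the factor $e^{-\al\Xi_T-\al^2T/2}$. Then (a) follows from Theorem \ref{ballot} and \eqref{slope}.

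For (b), put $v'=v+A\br s_T^\theta$ and apply Theorem \ref{ballot} on both $[0,s]$ and $[s,T]$. Integrating over $|\Xi_s|\le v'$ gives the bound
$$e^{Cv-\al^2T/2}\,v'^{\,5}(1+s)^{-3/2}(1+T-s)^{-3/2},$$
and $5\theta-\frac32=-\frac54$.

For (c), we may take $s$ on the grid, since moving it by $O(1)$ only introduces perturbations. Condition on $\Xi_s=z\le v-\br s_T^\theta$ and apply (a) to the three branches. Up to a polynomial in $v+|z|$, a unit interval of values of $z$ contributes
$$e^{-\al z-4s}\big(e^{\al(v+z)-4(T-s)}\big)^2.$$
Summing gives (c). It does so even if $\br t^\theta_T$ in the barrier is replaced by $\frac34\br t_T^\theta$, because $\al>2$.

For a perturbation $\Lambda$ and a set $E$ of paths, the Cameron--Martin formula and Chebyshev's inequality give
\begin{equation}\label{CM}
\PP(|\Lambda|\ge y,\ W\in E)\le2e^{-cy^2}\,\PP(W\in E^{Cy}),
\end{equation}
where $E^y$ is the $y$-neighborhood of $E$ in the sup norm. Let $j$ be the integer part of $\max(|\Lambda|-\br t_T^{\theta/2})_+$, taken over all the perturbations and their times. The unperturbed walk satisfies the constraints relaxed by $j+1+\br t_T^{\theta/2}$. Relaxing all constraints by $y$ multiplies each of our bounds by at most $e^{Cy}$. If $j\ge1$, some perturbation is at least $y=j+\br t_T^{\theta/2}$ in absolute value. Apply \eqref{CM} and sum $e^{-cy^2+Cy}$ over $j$ and $t$. This proves (a)--(c). The terms with $j\ge w-1$ give (d).
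\end{proof}

To apply the lemma, consider forms $b$ satisfying
\begin{equation}\label{pert}
|b|_\om\le Ce^{2t}\big(1+e^td(x,\cdot)\big)^{-3}.
\end{equation}
Then $\xi(b)$ has bounded variance, and bounded covariance with $\xi(b')$ whenever $|b'|_\om\le Cd(x',\cdot)^{-2}$. If $d(x,y)\le Ce^{-t}$, then $\Ga_t(y)-\be_t(x)$ is of this form. The bounded time change in $\be$ is also a perturbation. So the variables $\Ga_t(y)-\al t$ form a perturbed walk.

For two points with $d(x,x')=e^{-s}$ we are in the situation of (c). Indeed, $\be(x)$ up to time $s-1$ and the increments of $\be(x)$ and of $\be(x')$ after time $s+1$ use disjoint regions of $M$.

We now transfer these estimates to the zeros.

\begin{prop}\label{transfer}
Let $x\in M$ and $T\in\tcal$. Parts {\rm(a)} and {\rm(b)} of Lemma \ref{walk} remain true if each $\Xi_t+\al t$ is either $X_t(y)$ with $d(x,y)\le Ce^{-t}$, or $\be_{t'}(x)$ with $|t-t'|\le C$. If $T=n$, the last of these may also be $\sup_qX$, for a cell $q$ at bounded distance from $x$. Part {\rm(c)} holds for two points $x,x'$, with $s=\min(T,\log_+(1/d(x,x')))$. Moreover:

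{\rm(d$'$)} For $T=n$, the bound in {\rm(a)} gains a factor that tends to $0$ as $w\to\infty$, uniformly in $v,z,k$, if we also require one of the following: $J>w$; or $|Y|>w$ for a listed error; or $|\xi(b)|>w+\br t^\theta$ for one of boundedly many forms \eqref{pert} attached to each time $t$.
\end{prop}

\begin{proof}
Couple with $P=\{x\}$ or $P=\{x,x'\}$, and list the errors of all the variables that occur. Work on $\{J=j\}\subset\ecal_j$. Put $T'=\min(T,(n-j)_+)$, and drop the constraints at times in $[T',T)$.

Split each Gaussian variable into its parts inside and outside $N_j$. At times $t\le n-j$ the inner parts have standard deviation $O(e^{-2(n-j-t)})$. At the other $O(1+j)$ times they have variance $O(1+j)$. Let $\Om_j$ be $C(1+j)$, plus the largest absolute value of an inner part, plus the largest $(Y^{(j)})_+$. Then $\Om_j$ is moderate.

The outer parts are independent of $\gcal_j$. They form perturbed walks of length $T'$, whose Brownian motions are defined after resampling $\xi|_{N_j}$. At times before $T'$ we have $Y^{(j)}=0$, and at the final time only an upper bound for the error is needed. So by \eqref{J} these walks satisfy the remaining constraints relaxed by $\Om_j$.

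Conditionally on $\gcal_j$, Lemma \ref{walk} therefore gives the required bound multiplied by $e^{C\Om_j}$. If $s\ge T'$ in (b) or (c), then $\br s_T\le j$ and we use (a) instead. Now sum over $j$, using \eqref{tail}.

For (d$'$), the large values of $j$ are handled by \eqref{tail}. For fixed $j$, the $Y^{(j)}$ and the inner parts are tight uniformly in $k$. Hence Cauchy--Schwarz and Lemma \ref{walk}(d) give a factor that tends to $0$.
\end{proof}

Cut $M$ into the Voronoi regions of a maximal $k^{1/4}$-separated set, and tile each region by the unit cubes of a normal coordinate system. The cubes contained in their regions cover all but $o(e^{4n})$ of the volume. Cover the rest by $o(e^{4n})$ unit balls. From now on these cubes and balls are our cells $q$, with centers $x_q$.

Call $q$ {\it high\/} if $\sup_qX>m_n+u$. Let $E_q^K$ be the event that $q$ is high and
$$X_t(x_q)\le\al t+K-\br t^\theta\qquad\text{for all }t\in\tcal.$$

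\begin{prop}\label{good}
{\rm(i)} $(\max X-m_n)_+$ is tight.

{\rm(ii)} The probability that $E_q^K$ fails for some high cell $q$ is at most $\eta_K$, where $\eta_K\to0$ as $K\to\infty$.

{\rm(iii)} With $s=\min(n,\log_+(1/d(x_q,x_{q'})))$,
$$\PP(E_q^K)\le C_Ke^{-4n},\qquad\PP(E_q^K\cap E_{q'}^K)\le C_K\,e^{4s-8n-\br s^\theta}.$$

{\rm(iv)} For large $K$, $\liminf_ke^{4n}\min_q\PP(E_q^K)>0$.
\end{prop}

\begin{proof}
For each $t\in\tcal$ choose an $e^{-t}$-net for $d$ with $O(e^{4t})$ points, and let $\pi_tx$ be a net point nearest to $x$. Let $\ucal_v$ be the event that $X_t\le\al t+v+\br t^\theta$ on the $t$-th net for every $t$. Decompose its complement according to the first time of failure, and apply (a). This gives
$$\PP(\ucal_v^c)\le C\sum_t(v+\br t^\theta)^2e^{-\al(v+\br t^\theta)},$$
which tends to $0$ as $v\to\infty$. Applying (a) to each cell gives
$$\PP(\ucal_v,\ \max X>\al n+z)\le C(v+z)^2e^{-\al z},\qquad z>0.$$
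This proves (i).

On $\ucal_v$, by (b), the expected number of high cells that violate the barrier of $E_q^K$ at a time with $\br s\ge r$ is at most $C_vr^{-1/4}$. A violation with $\br s<r$ forces
$$X_s(x_q)-X_s(\pi_sx_q)>K-v-2r^\theta,$$
which is covered by (d$'$). Choosing $v$, then $r$, then $K$ large proves (ii). Part (iii) is (a) and (c).

For (iv), consider the event that $\be_t(x_q)-\al t\le K/2-2\br t^\theta$ on $\tcal$ and $\be_n(x_q)-\al n\ge K/4$. By Theorem \ref{ballot} and \eqref{slope}, its probability is at least $cK^2e^{-\al K/4-4n}$ for large $k$. By (d$'$) with $w=K/10$, for large $K$, on at least half of this event all errors are at most $K/10$ in absolute value and $|\Ga_t-\be_t|\le K/10+\br t^\theta$ on $\tcal$. There $E_q^K$ occurs.
\end{proof}

\begin{lem}\label{Dlem}
{\rm(i)} $\E D_l^K(x)\le C_K$. If the factor $(\ga l-\be_l)_+$ is omitted, the expectation is at most $C_Kl^{-1/2}$.

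{\rm(ii)} $\E[D_l^K(x)D_l^K(x')]\le C_Ke^{4s-s^\theta}$, where $s=\min(l,\log_+(1/d(x,x')))$.

{\rm(iii)} There are events $\ucal'_v$, with $\PP(\ucal_v')\to1$ as $v\to\infty$, such that $\E[D_l^K(x);\ucal'_v]\le C_v$ for all $K$ and $l$.
\end{lem}

\begin{proof}
Under the weight $e^{\ga W_l-4l}$, the process $W_t-\ga t$ is a Brownian motion. Condition on its endpoint, and use $t^\theta\le\br t_l^\theta+2tl^{\theta-1}$. Theorem \ref{ballot} gives, for $p=0,1$,
$$\E\big[(1+|\ga l-W_l|)^pe^{\ga W_l-4l};\ W_t-\ga t\le v+Ct^\theta,\ t=0,\dots,l\big]\le Cv^2l^{(p-1)/2}.$$
The argument based on \eqref{CM} applies to these weighted expectations, with $t^{\theta/2}$ in place of $\br t_T^{\theta/2}$. This proves (i).

It also proves (iii), where $\ucal_v'$ is the event that $\Ga_t\le\ga t+v+t^\theta$ on an $e^{-t}$-net for every $t\in\N$. Indeed, a union bound gives $\PP((\ucal_v')^c)\le C\sum_te^{-\ga(v+t^\theta)}$.

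For (ii), condition on $W_s-\ga s=z\le v-\frac34s^\theta$, where $v$ is the relaxed barrier height. A unit interval of such $z$ has probability at most $Ce^{-\ga z-4s}$, and each branch contributes at most $C(v+|z|)^3e^{\ga z+4s}$. Sum over $z$, and use \eqref{CM} as before.
\end{proof}

\section{Proof of Theorem \ref{main}}

Fix $K$ and an integer $R\ge1$. Group the unit cubes, except for a vanishing proportion, into cubes $Q$ of side $R$. Let $x_Q$ be the center of $Q$, and put $E_Q=\bigcup_{q\subset Q}E_q^K$. A {\it test functional\/} is $F(\xi)=f(\xi(a^1),\dots,\xi(a^p))$, with $f$ bounded and Lipschitz and the $a^i$ fixed smooth forms. We define $F(\lcal)$ in the same way.

\begin{lem}\label{first}
There are universal numbers $\kappa_r=\kappa_r(R,K)\ge0$ such that
$$\lim_{l,r\to\infty}\limsup_{k\to\infty}\max_Q\Big|e^{4n}\E\big[1_{E_Q}F(\lcal)\big]-e^{-\ga u}\kappa_r\,\E\big[F(\xi)D_l^K(x_Q)\big]\Big|=0.$$
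\end{lem}

\begin{proof}
We may assume $F\ge0$. Constants may depend on $R,K,u$ and $F$. Put $x=x_Q$, couple with $P=\{x\}$, and take $y=x$ in all the errors. Call an event {\it negligible\/} if $e^{4n}$ times its probability tends to $0$ in the iterated limit above.

\smallskip\noindent{\it Step 1: the middle times.}
Call $t\in\tcal$ {\it early\/} if $t\le l-t_0$, {\it late\/} if $t\ge\tau_r$, and {\it middle\/} otherwise. Let $E^0$ be $E_Q$ with the middle constraints removed, and put
$$\mcal(A)=\{\be_t(x)\le\al t+A\br t^\theta\ \text{ for }t\in\tcal\cap[l,n-r]\}.$$
Apply (d$'$) with $w=\min(l,r)^\theta$ to $E_Q$ and to $E^0\cap\mcal(5)$. Outside negligible parts of these events, $J\le r$, and at middle times
$$|(X_t(x_q)-\al t)-(\be_{t'}(x)-\al t')|\le5\br{t'}^\theta-\br t^\theta-K,$$
where $t'$ is the point of $[l,n-r]$ nearest to $t$. So, up to negligible events, $E_Q$ lies between $E^0\cap\mcal(-5)$ and $E^0\cap\mcal(5)$. By (b), the difference of these two events is negligible.

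The forms $e^{2l}1_{d(x,\cdot)\le e^{-l}}a^i$ satisfy \eqref{pert}, and $\lcal(a^i)-\xi(a^i)=O_*(\de_n)$. So we may also replace $F(\lcal)$ by $F_l:=F(1_{d(x,\cdot)>e^{-l}}\,\xi)$.

\smallskip\noindent{\it Step 2: the two ends.}
By \eqref{approx}, the early constraints agree with those in $D_l^K(x)$, up to changing $K$ by $o(1)$ and discarding an event of probability $o(e^{-4n})$. The latter constraints depend only on $\xi$ on $\{d(x,\cdot)>e^{-l}\}$.

On $\{J\le r\}$, by \eqref{J} and \eqref{H},
$$\sup_qX=\be_{n-r}+H_q+O(\ep_r),\qquad X_t(x_q)=\be_{n-r}+H_{q,t}+O(\ep_r)$$
at late times. Put $b=\al(n-r)-\be_{n-r}$. Up to errors $O(\ep_r)+o(1)$ in the endpoints, the remaining conditions in $E^0$ say that $b\in I=\bigcup_qI_q$, where
$$I_q=\Big(\max_{t\text{ late}}\big(H_{q,t}-\ga(t-n+r)-K+\br t^\theta\big),\ \ H_q-\ga r\Big).$$
The set $I$ is $\gcal_r$-measurable. We sandwich $E^0$ between the events obtained by slightly shrinking and enlarging the $I_q$. Since the $H_q$ are moderate, the conditioning argument of Proposition \ref{transfer} shows that these events meet $\mcal(5)\cap\{J>r\}$ negligibly, even when the $I_q$ are enlarged by $1$. Hence (a) and (b) apply to them also.

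The sandwiching events are independent of the Brownian bridges between consecutive grid times in $[l,n-r]$. On $\mcal(-5)$, the conditional probability that one of these bridges crosses the line $\al t$ is at most $\sum\exp(-c\br t^{2\theta})$, summed over those times, and this tends to $0$. So we may replace $\mcal(\pm5)$ by the condition that $\be_t\le\al t$ on all of $[l,n-r]$. We treat $\be$ as a standard Brownian motion on this interval; the time change only moves the thresholds by $O(e^{-l})$.

\smallskip\noindent{\it Step 3: factorization.}
Condition on $\gcal_r$ and on $\xi$ on $\{d(x,\cdot)>e^{-l}\}$. Put $a=\al l-\be_l$ and $T=n-r-l$. By the reflection principle, the density of $b$ on the barrier event is
$$e^{-\al^2T/2-\al(a-b)}\,\frac{e^{-(a-b)^2/2T}-e^{-(a+b)^2/2T}}{\sqrt{2\pi T}},\qquad a,b>0.$$
By \eqref{slope}, this equals
$$(1+o(1))\,e^{-4n-\ga u}\cdot a\,e^{4l-\ga a}\cdot\sqrt{2/\pi}\;b\,e^{4r+\ga b},$$
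and it is at most $C_{l,r}e^{-4n}ab\,e^{3b}$. After integration against $F_l$ and the early constraints, the factor in $a$ gives $\E[F_lD_l^K(x)]$. By independence and Lemma \ref{Dlem}(i), this is $\E[F(\xi)D_l^K(x)]+O(e^{-2l})$. The factor in $b$ gives
\begin{equation}\label{kappa}
\sqrt{2/\pi}\;e^{4r}\,\E\int_Ib_+e^{\ga b}\,db.
\end{equation}

The integrand is increasing. So moving the endpoints of $I_q$ by $\ep$ changes the integral by at most $C\ep$ times the integral over $I_q$ enlarged by $1$. By (a), the enlarged events have probability $O(e^{-4n})$. Hence the two sides of the sandwich agree in the limit.

Finally, restricting \eqref{kappa} to $b\le r^A$, with $A$ large, changes it by $o_r(1)$. So does discarding the event that some $|H-\hat H|$ exceeds $\de_r^{1/2}$. We may therefore replace $H$ by $\hat H$. The integral is then a bounded continuous function of the $\hat H$, so \eqref{kappa} converges to a universal number $\kappa_r$ as $k\to\infty$.
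\end{proof}

Take $R=1$, $F=1$ and $K$ large, and sum over $Q$. Lemma \ref{first} and Proposition \ref{good}(iv) show that $\kappa_r\,\E D_l^K(M)$ has a positive finite limit as $l,r\to\infty$ independently. Hence each factor does. Lemma \ref{first} then shows that $\E[F\,D_l^K(A)]$ converges for all $F$ and all Jordan measurable $A$.

By Lemma \ref{Dlem}(ii), $D_l^K(A)$ is bounded in $L^2$. So it has a weak limit $D^K(A)$, and
\begin{equation}\label{atom}
\E D^K(A)\le C_K\int_A\Om_M,\qquad\E D^K(A)^2\le o_\de(1)\int_A\Om_M,
\end{equation}
the latter when $A$ has $d$-diameter at most $\de$. For general $R$ it follows that $\kappa_r$ has a limit $\kappa(R,K)\le R^4\kappa(1,K)$, and that
\begin{equation}\label{mean}
\E\Big[F(\lcal)\sum_{Q\subset A}1_{E_Q}\Big]\longrightarrow e^{-\ga u}R^{-4}\kappa(R,K)\,\E\big[F(\xi)D^K(A)\big].
\end{equation}
Put $c_K=\limsup_RR^{-4}\kappa(R,K)$ and $\nu^K=c_Ke^{-\ga u}D^K$.

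\begin{lem}\label{pos}
$0<D<\infty$ almost surely.
\end{lem}

\begin{proof}
Since $D^K(M)$ increases with $K$, finiteness follows from Lemma \ref{Dlem}(iii).

Shifting $\xi$ by a smooth form $\psi$ changes all $\Ga_t(x)$ and $\be_l(x)$ by bounded amounts. Thus $D_l^K(M)(\xi+\psi)$ is at most $CD_l^{K+C}(M)(\xi)$ plus a term whose mean tends to $0$, by Lemma \ref{Dlem}(i). Cameron--Martin densities lie in $L^2$, so we can pass to weak limits and get $D(\xi+\psi)\le CD(\xi)$. The event $\{D>0\}$ is therefore invariant under a dense space of Cameron--Martin shifts, and so has probability $0$ or $1$. Its probability is positive because $\E D^K(M)>0$.
\end{proof}

The last ingredient replaces all higher moment calculations. Let $\mu_k(A)$ be the maximum of $X-m_n$ over the cells with center in $A$. Define $\mu_k^l(A)$ in the same way with $X-X_l$ in place of $X$. Given any sequence of values of $k$, pass to a subsequence along which $\lcal$, $\mu_k(A)$ and $\mu_k^l(A)$ converge jointly in law to $\xi$, $\mu(A)$ and $\mu^l(A)$. We do this for the countably many forms and sets used below, allowing infinite values.

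\begin{lem}\label{indep}
For disjoint compact sets $A_1,\dots,A_p$, the variables $\mu(A_i)$ are conditionally independent given $\xi$.
\end{lem}

\begin{proof}
Choose disjoint open sets $O_0,\dots,O_p$ whose union has full measure, with $A_i\subset O_i$ for $i\ge1$. Fix $l$ large. Consider the variables $\lcal(a)$ with $a$ supported in $O_i$, together with the $\mu_k^l(A')$ for $A'\subset A_i$. By Lemmas \ref{sums} and \ref{sup} and a union bound over the cells, they are within $o(1)$, in probability, of $\fcal_{O_i}$-measurable variables.

So in the limit the families $\big(\xi|_{O_i},(\mu^l(A'))_{A'\subset A_i}\big)$ are independent. The restrictions $\xi|_{O_i}$ generate $\xi$, and hence the families $(\mu^l(A'))_{A'\subset A_i}$ are conditionally independent given $\xi$.

Now $X_l$ is tight in $C^1(M,\om)$ and converges to $\Ga_l$. Therefore $\mu(A_i)$ is the limit of $\max_{A'}\big(\mu^l(A')+\Ga_l(x_{A'})\big)$ over finer and finer partitions of $A_i$, where $x_{A'}\in A'$. The lemma follows.
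\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{main}]
Let $u$ avoid the atoms of all the $\mu(A)$. For a sequence $\de\to0$, choose disjoint compact Jordan measurable sets $A_i$ of $d$-diameter at most $\de$, which cover $M$ up to $\Om_M$-measure $\de$. Let $I_i$ be the indicator that some cell centered in $A_i$ is high, and let $I_i^K\le I_i$ be the indicator that $E_q^K$ occurs for such a cell. Pass to their limits along a further subsequence, and put
$$p_i=\E[I_i|\xi],\qquad p_i^K=\E[I_i^K|\xi].$$

By Proposition \ref{good}(iii), the expected number of pairs of distinct cubes $Q,Q'$ within $d$-distance $\de$ for which both $E_Q$ and $E_{Q'}$ occur is $o_R(1)+o_\de(1)$. Indeed, the cells within $\sqrt R$ of the boundary of their cube contribute $O(R^{-1/2})$. The other pairs have $\br s\ge\min(\log\sqrt R,\log\frac1\de)-C$, and $\sum_se^{-\br s^\theta}$ has uniformly small tails.

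We may therefore replace the count in \eqref{mean} by its indicator. Test functionals bounded by $1$ determine the $L^1$ norm. Letting $R\to\infty$, we get
$$\sum_i\E\,|p_i^K-\nu^K(A_i)|=o_\de(1).$$
With \eqref{atom}, this gives
\begin{equation}\label{prod}
\E\prod_i(1-p_i^K)=\E e^{-\nu^K(M)}+o_\de(1).
\end{equation}

Next we remove the barrier. Put $\la=\sum p_i$, $\la^K=\sum p_i^K$, and
$$\varpi=\PP(I_i\ne I_i^K\text{ for some }i\,|\,\xi).$$
Then $\E\varpi\le\eta_K$, by Proposition \ref{good}(ii). By Lemma \ref{indep}, $\E[(\sum I_i)^2|\xi]\le\la+\la^2$. So Cauchy--Schwarz gives $\la-\la^K\le(1+\la)\sqrt\varpi$. Where $\varpi\le\frac14$ this implies $\la-\la^K\le2(1+\la^K)\sqrt\varpi$, and hence
$$0\le\prod(1-p_i^K)-\prod(1-p_i)\le(\la-\la^K)\,e^{1-\la^K}\le C\sqrt\varpi.$$

By Lemma \ref{indep} again, $\E\prod(1-p_i)$ is the limiting probability that no cell centered in $\bigcup A_i$ is high. The probability of a high cell elsewhere is at most $\eta_K+C_K\de+o(1)$. Letting $\de\to0$ in \eqref{prod}, we obtain
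\begin{equation}\label{final}
\PP(\mu(M)\le u)=\E\exp\big(-c_Ke^{-\ga u}D^K(M)\big)+O(\sqrt{\eta_K}).
\end{equation}

As the limit of $\sum p_i^K$, the variable $\nu^K(M)$ increases with $K$. It is not identically zero for large $K$, because by Proposition \ref{good}(iii),(iv) and the second moment method, some $E_q^K$ occurs with probability bounded below. Since $D^K(M)\uparrow D$, Lemma \ref{pos} shows that $c_K$ converges to some $c_\infty\in(0,\infty]$. This limit is finite, by \eqref{final} and Proposition \ref{good}(i).

The resulting distribution function is continuous and does not depend on the subsequence. Hence, for all $u$,
$$\PP(\max X\le m_n+u)\longrightarrow\E\exp\big(-c_\infty D\,e^{-\ga u}\big).$$
Finally, $\zeta(3)^{1/2}m_n$ differs from $\sqrt{2\zeta(3)}\,(\log k-\frac38\log\log k)$ by an absolute constant, which we absorb into $C_*$.
\end{proof}

\section{Remarks}

The geometry of $M$ enters Theorem \ref{main} only through $D$. The constants $C_*$ and $C(\la)$ are determined by the common zeros of two Gaussian entire functions on $\C^2$. We have no closed formula for them.

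For divisors on a surface, the variance constant in \cite{SZ4,Sh} involves $\zeta(4)$. In the proof of Lemma \ref{local}, the interaction of the two divisors adds $\zeta(3)-\zeta(4)$, and this accounts for the appearance of $\zeta(3)$ here.

In dimension $m\ne2$, the variance order $k^{m-2}$ suggests that the kernel $d(x,y)^{2-m}$ also produces a log-correlated field. We have not proved a limit law in that case. For $m\ge3$, our method would require an analogue of Lemma \ref{crowd} for the intersection of $m-1$ random divisors.

\end{document}
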